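# Rectifiability of arbitrary Radon measures from the center of mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Radon measure on $\mathbb R^n$ is a sum of rectifiable measures of dimensions $0,\dots,n$ if and only if, at almost every $x$, the relative displacement of the center of mass of $B(x,r)$ is square integrable with respect to $dr/r$. No doubling condition or density bound is assumed, and no dimension is prescribed. The same holds for smooth even weights, radial or not. The theorem contains the $\alpha$-number criteria of Azzam–Tolsa–Toro and of Dąbrowski, and its proof uses neither.

## 1. Introduction

Let $\mu$ be a Radon measure on $\mathbb R^n$. It is *$d$-rectifiable* if $\mu\ll\mathcal H^d$ and it is carried by countably many Lipschitz images of $\mathbb R^d$. For $d=0$ this means purely atomic. Balls are open, and $\mathcal H^d_L=\mathcal H^d|_L$ is normalized to be Lebesgue measure when $L$ is a $d$-plane.

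Let $F_B(\mu,\nu)$ be the supremum of $|\int h\,d(\mu-\nu)|$ over 1-Lipschitz functions $h$ vanishing outside $B$. For $B=B(x,r)$ with $\mu(B)>0$, set
$$
\alpha(x,r)=\inf_{c\ge0,\,L}\frac{F_B(\mu,c\mathcal H^d_L)}{r\mu(B)},\qquad
\beta(x,r)=\inf_L\Big(\frac1{\mu(B)}\int_B\frac{\operatorname{dist}(y,L)^2}{r^2}\,d\mu(y)\Big)^{1/2},
$$
where $L$ ranges over affine $d$-planes. We call $f$ *square summable at $x$* if $\int_0^1f(x,r)^2\,dr/r<\infty$.

### Previous results

* Azzam, Tolsa and Toro [ATT] proved that $\mu|_E$ is $d$-rectifiable if, at each $x\in E$, $\alpha$ is square summable and $\mu$ is *doubling at $x$*, that is, $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$. They showed that doubling cannot be dropped.
* Dąbrowski [D] replaced doubling by square summability of $\beta$. He uses the smaller coefficients $\hat\alpha,\hat\beta$, normalized by $\mu(3B)$ instead of $\mu(B)$, and deduces a criterion in terms of the Wasserstein distance $W_2$. To my knowledge this is the strongest previous result of this type without density assumptions.
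* Assume $0<\limsup_{r\to0}r^{-d}\mu(B(x,r))<\infty$ a.e. Mayboroda and Volberg [MV] proved that a.e. square summability of $r^{-d-1}|\int_{B(x,r)}(y-x)\,d\mu(y)|$ then implies $d$-rectifiability; see also [JNT]. Villa [V] proved the converse.

The square function criteria in [AT, ENV, TT, L] also assume density bounds.

### New results

The relative displacement of the center of mass is
$$
b_0(x,r)=\frac1{r\mu(B(x,r))}\Big|\int_{B(x,r)}(y-x)\,d\mu(y)\Big| .
$$
Call $\varphi\in C_c^\infty(B(0,1))$ *admissible* if it is even and nonnegative and $\varphi(0)>0$. Put
$$
K(z)=z\varphi(z),\qquad T_r\mu(x)=\int K\Big(\frac{y-x}r\Big)d\mu(y),\qquad b(x,r)=\frac{|T_r\mu(x)|}{\mu(B(x,r))}.
$$
Given $\Lambda\ge1$, let $\mathcal D_M(x)=\{r\in(0,1):\mu(B(x,\Lambda r))\le M\mu(B(x,r))\}$.

**Theorem 1.1.** *Let $\mu$ be any Radon measure on $\mathbb R^n$, let $E\subset\operatorname{spt}\mu$ be Borel, let $\varphi$ be admissible and let $\Lambda\ge1$. The following are equivalent.*

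(a) *$\mu|_E=\mu_0+\dots+\mu_n$, where each $\mu_d$ is $d$-rectifiable.*

(b) *$b_0$ is square summable at $\mu$-a.e. $x\in E$.*

(c) *$b$ is square summable at $\mu$-a.e. $x\in E$.*

(d) *For $\mu$-a.e. $x\in E$ and every $M<\infty$, $\int_{\mathcal D_M(x)}b(x,r)^2\,dr/r<\infty$.*

Compared with [ATT], the supremum over all Lipschitz functions is replaced by one fixed vector field, the doubling hypothesis disappears, and the dimension becomes part of the conclusion. Section 6 shows by elementary arguments that the hypotheses of [ATT] imply (c), and that those of [D] imply (d). We do not claim to recover [MV], whose hypothesis does not directly give (b) where the lower density vanishes.

Let $\mathring\alpha$ be defined like $\alpha$, using only planes through $x$. The theorem of [ATT] then takes the following form, with no doubling hypothesis.

**Corollary 1.2.** *If $\mathring\alpha$ is square summable $\mu$-a.e. on $E$, then $\mu|_E$ is $d$-rectifiable. This remains true if $\mathring\alpha$ is normalized by $\mu(B(x,\Lambda r))$.*

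The proof also gives a qualitative result.

**Theorem 1.3.** *Suppose $b(x,r)\to0$ as $r\to0$ for $\mu$-a.e. $x\in E$. Then for $\mu$-a.e. $x\in E$ there is an integer $d=d(x)$ such that every tangent measure at $x$ is $c\mathcal H^d_V$ for a $d$-dimensional linear subspace $V$. Moreover, $\mu(B(x,2r))/\mu(B(x,r))\to2^{d}$.*

Section 8 shows that the exponent 2 in (c) is sharp. It also extends the principal value theorem of Mattila and Preiss [MP], proved for ellipsoids in [CGTW], to all smooth norms.

## 2. Preliminaries

Write $\mu^{x,r}(A)=\mu(x+rA)$. The set $\operatorname{Tan}(\mu,x)$ consists of the nonzero Radon measures that are weak limits of $c_i\mu^{x,r_i}$, with $c_i>0$ and $r_i\to0$. We use three known results.

**(T1)** [P, Theorems 2.5 and 2.12], [M, Theorem 14.16]. For $\mu$-a.e. $x$, $\operatorname{Tan}(\mu,x)\neq\emptyset$, and whenever $\nu\in\operatorname{Tan}(\mu,x)$ and $y\in\operatorname{spt}\nu$, we have $\nu^{y,1}\in\operatorname{Tan}(\mu,x)$ and $\operatorname{Tan}(\nu,y)\subset\operatorname{Tan}(\mu,x)$.

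**(T2)** (Marstrand–Mattila; [M, Theorem 16.7 and Lemma 14.5].) Suppose that at $\mu$-a.e. point of a Borel set $Z$ the lower and upper $d$-densities are positive and finite, and all tangent measures have the form $c\mathcal H^d_V$. Then $\mu|_Z$ is $d$-rectifiable.

**(T3)** [T], [V, Theorem 1.2]. If $\mu$ is $d$-rectifiable, $0<d<n$, then $\alpha$ and $b_0$ are square summable $\mu$-a.e. These papers normalize by $r^d$. This is equivalent, since the density of $\mu$ is positive and finite a.e.

We use (T3) only to show that (a) implies the other conditions.

For $B=B(x,r)$ define the combined coefficient
$$
\gamma(x,r)=\inf_{c\ge0,\,L}\Big[\frac{F_B(\mu,c\mathcal H^d_L)}{r\mu(B)}+\Big(\frac1{\mu(B)}\int_B\frac{\operatorname{dist}(y,L)^2}{r^2}\,d\mu(y)\Big)^{1/2}\Big].
$$
The functions $\alpha,\beta,\gamma,b$ are Borel, with $\alpha,\beta\le1$, $\alpha\le\gamma\le2$ and $b\le C$. For a function $f(x,r)$ put
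$$
f_{[t]}(x,r)=f(x,tr),\qquad \mathcal Af(x,r)=\Big(\frac1{\mu(B(x,4r))}\int_{B(x,4r)}f(y,r)^2\,d\mu(y)\Big)^{1/2}.
$$
We write $\mathcal Af_{[t]}$ for $\mathcal A(f_{[t]})$. Constants depend only on $n$ and $\varphi$ unless otherwise indicated.

We say that $\mu$ is *$\varepsilon$-flat at $(x,r)$*, in dimension $d$, if some multiple $\nu=c\mu^{x,r}$, $c>0$, satisfies
$$
F_{B(0,1/\varepsilon)}(\nu,\mathcal H^d_V)<\varepsilon
$$
for some $d$-dimensional linear subspace $V$. This is an open condition on $\mu^{x,r}$ in the weak topology. All our coefficients are unchanged when $(\mu,x,r)$ is replaced by $(\nu,0,1)$.

Fix $R\ge1$ and consider balls $B(z,t)$ with $|z|\le R$, $1/R\le t\le R$ and $\operatorname{dist}(z,V)\le t/2$. The following hold uniformly as $\varepsilon\to0$.

**(F1)** $\nu(B(z,t))\approx t^d$, with constants depending only on $n$.

**(F2)** The coefficients $\alpha,\beta,\gamma$ of $\nu$ at $(z,t)$ are $o(1)$, and their infima are attained. Minimizing planes are $o(1)$-close to $V$, and minimizing constants are $1+o(1)$.

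These follow by compactness. As $\varepsilon\to0$, a subsequence of the measures converges to some $\mathcal H^d_V$. Planes for which the minimized quantity tends to zero must eventually meet every small ball centered on $V$ inside the limiting ball. They therefore converge to $V$, and then $c\to1$. In particular, minimizing sequences stay in a compact set.

## 3. Two local estimates

The first estimate is a quantitative relative of the Taylor expansion used in [MP, JNT] for symmetric measures.

**Lemma 3.1.** *There are $\theta,\varepsilon_0\in(0,1)$ such that, wherever $\mu$ is $\varepsilon_0$-flat,*
$$
\beta_{[\theta]}\le\tfrac12\beta+C\,\mathcal Ab_{[1/2]}.
$$

*Proof.* Pass to $(\nu,0,1)$. Let $L$ minimize $\beta=\beta(0,1)$, and let $\pi$ be the orthogonal projection onto $L$. The affine map $h(y)=y-\pi y$ has as its linear part the projection $N$ onto the normal space $L^\perp$. Put
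$$
w(y)=\int\varphi(2(z-y))\,d\nu(z),\qquad H(y)=\frac1{w(y)}\int h(z)\varphi(2(z-y))\,d\nu(z).
$$
By (F1) and $\varphi(0)>0$, there is $c_0\in(0,1/2)$ such that $w\approx1$ on $B(0,c_0)$. Differentiating under the integral gives $|DH|+|D^2H|\le C\beta$ there. Also
$$
H(y)-h(y)=\frac{NT_{1/2}\nu(y)}{2w(y)}.
$$
So the affine map $A(y)=h(y)-H(0)-DH(0)y$, which takes values in $L^\perp$, satisfies
$$
|A(y)|\le C\beta|y|^2+C|T_{1/2}\nu(y)|\qquad(|y|<c_0).
$$
By (F2) we may assume $\|DH(0)\|\le1/2$. The linear part of $A$ is then invertible on $L^\perp$, with inverse of norm at most 2. Thus $L'=A^{-1}(0)$ is a $d$-plane and $\operatorname{dist}(y,L')\le2|A(y)|$.

For $\theta<c_0$, and $\varepsilon_0$ small depending on $\theta$, we obtain
$$
\beta(0,\theta)\le C\theta\beta+C_\theta\,\mathcal Ab_{[1/2]}(0,1).
$$
Choose $\theta$ with $C\theta\le1/2$. ∎

The second estimate recovers all Lipschitz test functions from $K$, up to errors that we will absorb later.

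**Lemma 3.2.** *Let $d\ge1$. There is $C_0$ with the following property. For each $s\in(0,1/10)$ there are $\varepsilon,C_s>0$ such that, wherever $\mu$ is $\varepsilon$-flat,*
$$
\gamma\le C_0s\big(\alpha_{[4/s]}+\mathcal A\alpha_{[4s]}\big)+C_s\Big(\beta_{[4/s]}+\int_s^{1/s}\mathcal Ab_{[t]}\,\frac{dt}t\Big).
$$

*Proof.* Pass to $(\nu,0,1)$ and put $S=1/s$. Here $o(1)$ refers to $\varepsilon\to0$ with $s$ fixed. Let $L$ minimize $\beta=\beta(0,4S)$, let $\pi$ be the projection onto $L$, and set
$$
\ell=\operatorname{dist}(\cdot,L),\qquad \sigma=\pi_\#(\nu|_{B(0,4S)}),\qquad \Delta_j=L\cap B(\pi(0),j).
$$
Then $\int_{B(0,4S)}\ell\,d\nu\le C_s\beta$. We write $dz$ for $\mathcal H^d_L$.

*Step 1: test functions of mean zero.* Let $t\in\{s,S\}$, $z\in\Delta_3$ and $y\in B(z,t)$. Let $g$ be a Lipschitz function on $L$ that vanishes outside $B(z,t)$ and has $\int_Lg=0$. We claim that
$$
\Big|\int g\,d\sigma\Big|\le\operatorname{Lip}(g)\big(Ct^{d+1}\alpha(y,4t)+C_s\beta\big).\tag{3.1}
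$$
Put $G=(g\circ\pi)\min\{1,(2-\ell/t)_+\}$. Since $\|g\|_\infty\le t\operatorname{Lip}(g)$, we have $\operatorname{Lip}(G)\le2\operatorname{Lip}(g)$ and $|g\circ\pi-G|\le\operatorname{Lip}(g)\,\ell$. Also $\operatorname{spt}G\subset B(y,4t)\cap B(0,4S)$.

By (F2), a plane $L'$ minimizing $\alpha(y,4t)$ is the graph of an affine map over $L$, of height less than $t$ above $L\cap B(z,t)$. Hence $\int G\,d\mathcal H^d_{L'}$ is a multiple of $\int_Lg=0$. By (F1), $|\int G\,d\nu|\le C\operatorname{Lip}(g)t^{d+1}\alpha(y,4t)$. This proves (3.1).

*Step 2: the center of mass on the plane.* For $z\in L$ and $s\le t\le S$, let $X_t(z)=\int K((w-z)/t)\,d\sigma(w)$. We claim that
$$
\int_{\Delta_2}|X_t|\,dz\le o(1)\,\alpha(0,4S)+C_s\big(\beta+\mathcal Ab_{[t]}(0,1)\big).\tag{3.2}
$$
The components of $K((\cdot-z)/t)$ and their tangential derivatives have mean zero on $L$. So (3.1), at scale $S$ and with $y=0$, gives
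$$
|X_t|+|DX_t|\le C_s(\alpha(0,4S)+\beta)\quad\text{on }\Delta_3.
$$
By flatness and (F2), $|\int g\,d\sigma-\int g\,dz|\le o(1)\operatorname{Lip}(g)$ for all $g$ on $L$ vanishing outside $\Delta_3$. Take $g=\zeta|X_t|$, where $\zeta$ is 1-Lipschitz and $1_{\Delta_2}\le\zeta\le1_{\Delta_3}$. This gives
$$
\int_{\Delta_2}|X_t|\,dz\le\int_{\Delta_3}|X_t|\,d\sigma+o(1)(\alpha(0,4S)+\beta).
$$
Now let $y\in B(0,4S)\cap\operatorname{spt}\nu$ with $\pi y\in\Delta_3$. If $|y|<4$, comparing integrands gives $|X_t(\pi y)-T_t\nu(y)|\le C_s(\beta+\ell(y))$. If $|y|\ge4$, then $\ell(y)\ge1/2$, so $|X_t(\pi y)|\le C_s\ell(y)$. Integrating these bounds against $\nu$ proves (3.2).

*Step 3: a general test function.* Let $\Phi$ be the restriction of $\kappa\varphi$ to the linear space parallel to $L$, with $\kappa\approx1$ chosen so that $\int\Phi=1$. Put $\Phi_t=t^{-d}\Phi(\cdot/t)$ and $f_t=\Phi_t*\sigma$. On that space $\operatorname{div}K(u)=d\cdot\varphi(u)+u\cdot\nabla\varphi(u)$, so
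$$
t\,\partial_tf_t=\kappa t^{1-d}\operatorname{div}X_t.\tag{3.3}
$$
Let $h$ be 1-Lipschitz and vanish outside $B(0,1)$. Then $h_s=\Phi_s*(h|_L)$ is 1-Lipschitz, bounded by 1 and supported in $\Delta_2$. With $c=f_S(\pi(0))$, write
$$
\int h\,d\nu-c\int h\,dz=\int h\,d(\nu-\sigma)+\Big(\int h\,d\sigma-\int h_sf_s\,dz\Big)+\int h_s(f_s-f_S)\,dz+\int h_s(f_S-c)\,dz .
$$
We bound the four terms in absolute value.

The first is at most $C_s\beta$.

The second equals $\int_{\Delta_2}\int g_z\,d\sigma\,dz$, where $g_z(w)=(h(w)-h_s(z))\Phi_s(w-z)$. This function has mean zero and $\operatorname{Lip}(g_z)\le Cs^{-d}$. Apply (3.1) at scale $s$ and average over $y\in B(z,s)$ with respect to $\nu$. By (F1) and Fubini, the term is at most $Cs\,\mathcal A\alpha_{[4s]}(0,1)+C_s\beta$.

By (3.3) and integration by parts, the third is at most $C_s\int_s^S\int_{\Delta_2}|X_t|\,dz\,dt/t$. We apply (3.2), with $\varepsilon$ so small that the resulting coefficient of $\alpha(0,4S)$ is at most $s$.

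For the fourth, apply (3.1) at scale $S$, with $y=0$, to the first derivatives of $\Phi_S(z-\cdot)$. Their Lipschitz constants are at most $CS^{-d-2}$. Hence $|\nabla f_S|\le Cs\,\alpha(0,4S)+C_s\beta$ on $\Delta_2$, and the fourth term obeys the same bound.

Finally, $(\int_{B(0,1)}\ell^2d\nu)^{1/2}\le C_s\beta$. So the pair $(c,L)$ gives the required bound for $\gamma(0,1)$. ∎

## 4. Flatness and doubling

Following [MP, JNT], call $\nu$ *symmetric* if $T_r\nu=0$ on $\operatorname{spt}\nu$ for all $r>0$.

**Lemma 4.1.** *Let $\nu\ne0$ be a symmetric Radon measure supported in a $k$-plane $L$. Then either $\nu=c\mathcal H^k_L$, or $k\ge1$ and some tangent measure of $\nu$ is supported in a $(k-1)$-plane.*

*Proof.* We may assume $k\ge1$. Suppose that for some $r$ the smooth map $T_r\nu|_L$ has nonzero differential at a point of $\operatorname{spt}\nu$. Near that point, $\operatorname{spt}\nu$ lies in a smooth hypersurface of $L$. By (T1), tangent measures exist at $\nu$-a.e. nearby point. They are supported in tangent planes of the hypersurface, which gives the second alternative.

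Otherwise $\operatorname{div}_LT_r\nu=0$ on $\operatorname{spt}\nu$ for all $r$. By the computation in (3.3), for $y\in\operatorname{spt}\nu$ the positive number
$$
f(y)=r^{-k}\int\varphi\Big(\frac{z-y}r\Big)d\nu(z)
$$
does not depend on $r$. In particular $\nu(B(y,r))\le Cf(y)r^k$. For $y,y'\in\operatorname{spt}\nu$ it follows that
$$
|f(y)-f(y')|\le C|y-y'|\,r^{-k-1}\nu(B(y,r+|y-y'|))\to0\qquad(r\to\infty).
$$
So $f$ is constant and $\nu\ll\mathcal H^k_L$. Letting $r\to0$ at Lebesgue points gives $\nu=c\mathcal H^k|_{\operatorname{spt}\nu}$, where $c\int_L\varphi(z-y)\,dz=f$. Hence $\int_{L\setminus\operatorname{spt}\nu}\varphi((z-y)/r)\,dz=0$ for all $r$. Letting $r\to\infty$ gives $\operatorname{spt}\nu=L$. ∎

The next proof adapts Preiss's argument by a first bad scale [P, Theorem 2.6]. We start it from a tangent measure of minimal dimension.

**Proposition 4.2.** *Suppose that for $\mu$-a.e. $x\in E$ and every $M$,*
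$$
\lim_{r\to0}\int_{\mathcal D_M(x)\cap[r,2r]}b(x,t)^2\,\frac{dt}t=0.\tag{4.1}
$$
*Then for $\mu$-a.e. $x\in E$ there is $d=d(x)$ such that, for every $\varepsilon>0$, $\mu$ is $\varepsilon$-flat in dimension $d$ at $(x,r)$ for all small $r$.*

*Proof.* Fix $x$ where (4.1) and (T1) hold. Let $\nu=\lim c_i\mu^{x,r_i}$ be a tangent measure. We first show that
$$
T_t\nu(0)=0\quad\text{for all }t>0.\tag{4.2}
$$
This is trivial if $\nu(B(0,t))=0$. Otherwise $c_i\mu(B(x,tr_i))$ is bounded below and $c_i\mu(B(x,2\Lambda tr_i))$ is bounded above. So $[tr_i,2tr_i]\subset\mathcal D_M(x)$ for some $M$ and all large $i$. Since $c_iT_{ur_i}\mu(x)\to T_u\nu(0)$, Fatou's lemma and (4.1) give $\int_t^{2t}|T_u\nu(0)|^2du/u=0$. Continuity in $u$ yields (4.2). By (T1), every element of $\operatorname{Tan}(\mu,x)$ is therefore symmetric.

Let $d$ be the least integer such that some $\nu\in\operatorname{Tan}(\mu,x)$ is supported in a $d$-plane $L$. By Lemma 4.1, (T1) and minimality, any such $\nu$ equals $c\mathcal H^d_L$. If $p$ is the point of $L$ nearest to $0$, the normal component of $T_t\nu(0)$ is $(p/t)\int\varphi(z/t)\,d\nu$. So (4.2) for large $t$ gives $p=0$. Thus:

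$(*)$ *Every tangent measure at $x$ supported in a $d$-plane is $c\mathcal H^d_V$ with $V$ linear.*

Fix a small $\varepsilon\le\varepsilon_0/2$, and let $U$ be the open set of $r$ such that $\mu$ is $\varepsilon$-flat at $(x,r)$. Choose $R_i\to0$ with $c_i\mu^{x,R_i}\to\mathcal H^d_V$, so that $R_i\in U$ for large $i$. Suppose that the complement of $U$ accumulates at 0, and put $r_i=\sup((0,R_i)\setminus U)$. Then $r_i\notin U$ and $(r_i,R_i]\subset U$.

We have $r_i/R_i\to0$. Otherwise, along a subsequence, $c_i\mu^{x,r_i}$ would converge to a positive multiple of $\mathcal H^d_V$, forcing $r_i\in U$.

By (F1), $\mu(B(x,2t))\le C\mu(B(x,t))$ for $r_i\le t\le R_i/2$. So a subsequence of $\nu_i=\mu^{x,r_i}/\mu(B(x,r_i))$ converges to some $\nu\in\operatorname{Tan}(\mu,x)$. By openness, $\nu$ is not $\varepsilon$-flat at $(0,1)$.

Fix $R>1$. For large $i$, $\nu_i$ is $\varepsilon$-flat at $(0,R)$. The normalizing constants are bounded above and below, by (F1) and $1\le\nu_i(B(0,R))\le C_R$. Hence $\nu$ is $2\varepsilon$-flat at $(0,R)$, for every $R>1$. As $\nu$ is symmetric, Lemma 3.1 gives
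$$
\beta_\nu(0,R)\le2^{-j}\beta_\nu(0,\theta^{-j}R)\le2^{-j}\quad\text{for all }j.
$$
So $\nu$ is supported in a $d$-plane. By $(*)$ it is $\varepsilon$-flat at $(0,1)$, a contradiction. ∎

Theorem 1.3 follows: every sequence of blow-ups at $x$ has a subsequence which, suitably normalized, converges to some $\mathcal H^d_V$.

## 5. Proof that (d) implies (a)

### 5.1. Localization

Covering $B(y,R)$ by boundedly many sets of diameter less than $R$ shows that
$$
\int_{B(y,R)}\frac{d\mu(x)}{\mu(B(x,R))}\le C_1^2,\qquad C_1=C_1(n).\tag{5.1}
$$
Fix $s$ with $C_0s(1+C_1)\le1/2$. Then fix $\varepsilon=\varepsilon(n,\varphi)$ small enough for Lemmas 3.1 and 3.2 and for the uses of (F1) and (F2) below.

Condition (d) implies (4.1). By Proposition 4.2, $\mu$ is doubling at a.e. $x\in E$, so (c) holds. Therefore, up to a null set, $E$ is a countable union of compact sets $Z$ for which there are $d$ and $r_0\in(0,1)$ such that:

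* $\mu$ is $\varepsilon/2$-flat in dimension $d$ at $(x,r)$ for all $x\in Z$ and $r\le r_0$;
* $\sup_{x\in Z}\int_0^1b(x,r)^2\,dr/r<\infty$.

It suffices to show that $\mu|_Z$ is $d$-rectifiable. By (F1), $\mu$ is uniformly doubling on balls centered on $Z$ of radius at most $r_0$.

Let $\delta=\operatorname{dist}(\cdot,Z)$ and
$$
\Omega=\{(y,r):y\in\operatorname{spt}\mu,\ \delta(y)<\eta r,\ r<r_0\}.
$$
Translating a normalized blow-up at a point of $Z$ by a vector of length less than $\eta$ changes it by at most $C\eta\varepsilon^{-d}$ in $F_{B(0,1/\varepsilon)}$. So we can fix $\eta\in(0,1/2)$ such that $\mu$ is $\varepsilon$-flat throughout $\Omega$.

### 5.2. Square summability of the flatness coefficients

Let $\|\cdot\|_\tau$ be the norm of $L^2(\Omega\cap\{r>\tau\},\,d\mu\,dr/r)$. For $\tau>0$ it is finite on bounded functions. Here $O(1)$ denotes a bound independent of $\tau$. For bounded $f$ we have
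$$
\|f_{[t]}\|_\tau\le\|f\|_\tau+O(1),\qquad\|\mathcal Af\|_\tau\le C_1\|f\|_\tau+O(1),\tag{5.2}
$$
the first locally uniformly in $t\in(0,\infty)$.

Indeed, $y$ ranges over a set of finite measure, and for fixed $y$ the variable $r$ ranges over an interval. Dilating this interval by $t$ adds a set of $dr/r$-measure at most $|\log t|$. This proves the first bound. For the second, Fubini and (5.1) bound $\|\mathcal Af\|_\tau^2$ by $C_1^2$ times the integral of $f^2$ over $\{\delta(y)<5r,\ \tau<r<r_0\}$. For each $y$, this enlarges the range of $r$ by a set of measure at most $\log(5/\eta)$.

If $(y,r)\in\Omega$ and $y'\in Z$ is nearest to $y$, then doubling and the Lipschitz bound on $K$ give
$$
b(y,r)\le Cb(y',r)+C\delta(y)/r.
$$
Hence $\|b\|_0<\infty$. By Lemma 3.1 and (5.2),
$$
\|\beta\|_\tau\le\|\beta_{[\theta]}\|_\tau+O(1)\le\tfrac12\|\beta\|_\tau+O(1).
$$
So $\|\beta\|_0<\infty$.

This settles the case $d=0$. There, for $x\in Z$ and $r<r_0$, the point minimizing $\beta(x,r)$ lies in $B(x,r/4)$, and $\beta(x,r)\le1/8$. Thus
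$$
\mu(B(x,r/2))\ge(1-16\beta(x,r)^2)\,\mu(B(x,r)).
$$
For a.e. $x\in Z$ there is $r<r_0$ with $\sum_k\beta(x,2^{-k}r)^2<\infty$. Hence $\mu(\{x\})>0$.

From now on $d\ge1$. Lemma 3.2, (5.2) and $\alpha\le\gamma$ give $\|\gamma\|_\tau\le\frac12\|\gamma\|_\tau+O(1)$. So $\|\gamma\|_0<\infty$.

Put $r_k=2^{-k}$, for $k\ge k_0$, where $100r_{k_0}<r_0$. Let $\mathcal B_k$ consist of the balls $B=B(p,r_k)$, with $p$ in a maximal $r_k$-separated subset of $Z$. Set $\gamma_B=\gamma(p,10r_k)$.

The regions $(B(p,\eta r_k)\cap\operatorname{spt}\mu)\times(11r_k,22r_k)$ are disjoint subsets of $\Omega$. By doubling, the region of $B$ has measure comparable to $\mu(B)$, and $\gamma_B\le C\gamma$ on it. Therefore
$$
\sum_k\sum_{B\in\mathcal B_k}\gamma_B^2\,\mu(B)<\infty.\tag{5.3}
$$

### 5.3. Increments of the logarithm of the density

We now write the increments of a smoothed log-density as sums of mean-zero functions, plus errors that are quadratic in $\gamma_B$. This replaces the construction of a Lipschitz graph in [ATT, D].

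Let $Q$ be a smooth radial probability density on $\mathbb R^d$, supported in $B(0,1/2)$. Let $P$ be the density of $\sum_{j\ge0}2^{-j}\xi_j$, where the $\xi_j$ are independent with density $Q$. Then $P$ is smooth, radial and supported in the closed unit ball. With $P_k=r_k^{-d}P(\cdot/r_k)$ and $Q_k=r_k^{-d}Q(\cdot/r_k)$, we have
$$
P_k=Q_k*P_{k+1}\quad\text{on }\mathbb R^d.\tag{5.4}
$$
Extend these functions radially to $\mathbb R^n$ and put $\rho_k=P_k*\mu$. By flatness,
$$
\rho_k(x)\approx r_k^{-d}\mu(B(x,r_k))\qquad(x\in Z).\tag{5.5}
$$

For $B\in\mathcal B_k$, let $(c_B,L_B)$ minimize $\gamma_B$. By (F2), $c_Br_k^d\approx\mu(B)$ and $L_B$ meets $B$. Define
$$
e_B=P_{k+1}*(c_B^{-1}\mu-\mathcal H^d_{L_B}),\qquad q_B(x)=\gamma_B^2+r_k^{-2}\operatorname{dist}(x,L_B)^2,
$$
$$
A_B(x,y)=c_B^{-1}Q_k(x-y)\,(e_B(x)-e_B(y)).
$$
Choose $C/r_k$-Lipschitz functions $0\le\chi_B\le1$, supported in $2B$, with $\sum_{B\in\mathcal B_k}\chi_B=1$ on $\{\delta\le r_k/4\}$. Set
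$$
a_B(x)=\int\chi_B\Big(\frac{x+y}2\Big)A_B(x,y)\,d\mu(y),\qquad u_k=\sum_{B\in\mathcal B_k}a_B.
$$
On $4B$ we have $|e_B|+r_k|\nabla e_B|\le C\gamma_B$. The integrand defining $a_B$ is antisymmetric in $(x,y)$ and vanishes unless $x,y\in3B$. Hence
$$
\operatorname{spt}a_B\subset3B,\qquad\|a_B\|_\infty+r_k\operatorname{Lip}(a_B)\le C\gamma_B,\qquad\int a_B\,d\mu=0.\tag{5.6}
$$

**Lemma 5.1.** *For $x\in Z$,*
$$
\Big|\log\frac{\rho_{k+1}(x)}{\rho_k(x)}-u_k(x)\Big|\le C\sum_{B\in\mathcal B_k}q_B(x)1_{3B}(x).
$$

*Proof.* Introduce the kernel
$$
A(x,y)=Q_k(x-y)\,\frac{\rho_{k+1}(x)-\rho_{k+1}(y)}{\rho_{k+1}(x)^2},
$$
which does not depend on a choice of ball. Fix $B\in\mathcal B_k$ with $x\in3B$. We claim that
$$
\int|A-A_B|(x,y)\,d\mu(y)\le Cq_B(x),\qquad\int A_B(x,y)\,d\mu(y)=\log\frac{\rho_{k+1}(x)}{\rho_k(x)}+O(q_B(x)).\tag{5.7}
$$
Rescale so that $k=0$ and $c_B=1$. Write $L=L_B$, $\ell=\operatorname{dist}(\cdot,L)$, $\lambda=\mu-\mathcal H^d_L$ and $e_j=P_j*\lambda$ for $j=0,1$. Thus $e_1=e_B$. We have $\mu(10B)\approx1$ and
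$$
F_{10B}(\mu,\mathcal H^d_L)\le C\gamma_B,\qquad\int_{10B}\ell^2\,d|\lambda|\le C\gamma_B^2,\qquad|e_j|+|\nabla e_j|\le C\gamma_B\ \text{ on }4B.
$$

Each $W\in\{P_0,P_1,Q\}$ is a Lipschitz function of the squared norm. So, with $\pi$ the projection onto $L$,
$$
W(y-z)=W(\pi y-\pi z)+O(\ell(y)^2+\ell(z)^2).
$$
It follows that $W*\mathcal H^d_L=1+O(\ell^2)$. Using (5.4), it also follows that
$$
\int Q(x-y)P_1(y-z)\,d\mathcal H^d_L(y)=P_0(x-z)+O(\ell(x)^2+\ell(z)^2).\tag{5.8}
$$
Here the left side and $P_0(x-z)$ both vanish when $|x-z|>1$.

In particular $\rho_j=1+e_j+O(\ell^2)$. Also $\rho_j(x)\approx1$, by (5.5) and doubling. Therefore
$$
|A-A_B|(x,y)\le CQ(x-y)\,(q_B(x)+\ell(y)^2),
$$
which gives the first part of (5.7). Taylor expansion of the logarithm gives
$$
\log\frac{\rho_1(x)}{\rho_0(x)}=e_1(x)-e_0(x)+O(q_B(x)).
$$
The function $A_B(x,\cdot)$ is $C\gamma_B$-Lipschitz and supported in $4B$. Hence
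$$
\int A_B(x,y)\,d\mu(y)=\int Q(x-y)(e_1(x)-e_1(y))\,d\mathcal H^d_L(y)+O(\gamma_B^2)=e_1(x)-e_0(x)+O(q_B(x)),
$$
where the last step uses (5.8), integrated against $\lambda$. This proves (5.7).

By (5.7) for any one ball with $x\in3B$, the logarithm equals $\int A(x,y)\,d\mu(y)$ up to the permitted error. Insert $\sum_B\chi_B((x+y)/2)=1$ into this integral. The first part of (5.7) lets us replace $A$ by $A_B$ in each term, and the result is $u_k(x)$. ∎

### 5.4. Conclusion

We have $\int_{3B}q_B\,d\mu\le C\gamma_B^2\mu(B)$. By (5.3), the errors in Lemma 5.1 are summable over $k$ at $\mu$-a.e. point. It remains to bound the partial sums of the $u_k$, which we do by almost orthogonality.

Let $B\in\mathcal B_j$ and $B'\in\mathcal B_k$ with $j\le k$. By (5.6),
$$
\Big|\int a_Ba_{B'}\,d\mu\Big|\le C2^{j-k}(\gamma_B^2+\gamma_{B'}^2)\,\mu(B'),
$$
and the integral vanishes unless $B'\subset7B$. For fixed $B'$ and $j$ there are boundedly many such $B$. For fixed $B$ and $k$, the masses of such $B'$ sum to at most $C\mu(B)$. By (5.3), the sum over all pairs is finite. So $u=\sum_ku_k$ converges in $L^2(\mu)$.

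Fix $x\in Z$ and $N\ge k_0$. Let $\langle\cdot\rangle$ denote the average with respect to $(1-|y-x|/r_N)_+\,d\mu(y)$. By (5.6), bounded overlap and doubling,
$$
|u_k(x)-\langle u_k\rangle|\le C2^{k-N}\quad(k\le N),\qquad|\langle u_k\rangle|\le C2^{N-k}\quad(k>N).
$$
The first bound uses the Lipschitz estimate in (5.6), and the second uses the cancellation. Thus
$$
\Big|\sum_{k=k_0}^Nu_k(x)\Big|\le C+|\langle u\rangle|\le C+\frac C{\mu(B(x,r_N))}\int_{B(x,r_N)}|u|\,d\mu .
$$
By the differentiation theorem, the right side is bounded in $N$ for a.e. $x$.

Hence $\sup_N|\log\rho_N(x)|<\infty$ for a.e. $x\in Z$. By (5.5), the lower and upper $d$-densities are positive and finite there. Proposition 4.2 and (T2) now show that $\mu|_Z$ is $d$-rectifiable. ∎

## 6. Comparison with $\alpha$-numbers

Since $K$ is odd, $K((\cdot-x)/r)$ has integral zero on every plane through $x$. So
$$
b\le C\mathring\alpha.\tag{6.1}
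$$

*Proof of Corollary 1.2.* By (6.1), the hypothesis implies (d), with either normalization. If the integer $d(x)$ of Proposition 4.2 differs from $d$, then by compactness $\mathring\alpha(x,r)$ is bounded below for small $r$. So $d(x)=d$ a.e. on $E$, and Section 5 applies. ∎

For any $c\ge0$ and any $d$-plane $L$,
$$
r\mu(B(x,r))\,\mathring\alpha(x,r)\le F_{B(x,2r)}(\mu,c\mathcal H^d_L)+\operatorname{dist}(x,L)\,\mu(B(x,2r)).\tag{6.2}
$$
This is trivial if $\operatorname{dist}(x,L)\ge r$. Otherwise let $v=\pi_Lx-x$, use the plane $L-v$, and compare a test function $h$ with $h(\cdot-v)$.

**Lemma 6.1** (the hypotheses of [ATT] imply (c)). *If $\mu$ is doubling at $x$ and $\alpha$ is square summable at $x$, then so are $\mathring\alpha$ and $b$.*

*Proof.* Fix a radial admissible $\psi$, and let $x+m(t)$ be the barycenter of $\psi((z-x)/t)\,d\mu(z)$. In the definition of $\alpha(x,2r)$ it suffices to use planes $L$ that meet $B(x,2r)$. For such $L$ and $t\in\{r/2,r\}$, the function $(z-\pi_Lx)\psi((z-x)/t)$ is $C$-Lipschitz and has integral zero on $L$. By doubling,
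$$
|x+m(t)-\pi_Lx|\le C_x\,\frac{F_{B(x,2r)}(\mu,c\mathcal H^d_L)}{\mu(B(x,2r))}.
$$
Hence $|m(r)-m(r/2)|\le C_xr\alpha(x,2r)$. By (6.2), also $\mathring\alpha(x,r)\le C_x(\alpha(x,2r)+|m(r)|/r)$. Since $m(t)\to0$ as $t\to0$,
$$
\mathring\alpha(x,r)\le C_x\sum_{j\ge0}2^{-j}\alpha(x,2^{1-j}r).
$$
Apply Minkowski's inequality and (6.1). ∎

**Lemma 6.2** (the hypotheses of [D] imply (d)). *If $e=\hat\alpha+\hat\beta$ is square summable a.e. on $E$, then (d) holds with $\Lambda=30$.*

*Proof.* Constants here may depend on $M$. Let $Y_r=\{y\in\operatorname{spt}\mu:r\in\mathcal D_M(y)\}$. For $p\in Y_r$ and $x\in B(p,r)$ we claim that
$$
\int_{Y_r\cap B(p,r)}b(y,r)^2\,d\mu(y)\le Ce(x,8r)^2\mu(B(p,r)).\tag{6.3}
$$
Normalize so that $r=1$ and $\mu(B(p,1))=1$. Then $B(x,24)$, and the balls $B(y,1)$ with $y\in Y_1\cap B(p,1)$, have mass comparable to 1. We may assume that $e(x,8)$ is small. Take a small $e'>e(x,8)$, and choose competitors $(c,L)$ for $\hat\alpha(x,8)$ and $L'$ for $\hat\beta(x,8)$ with values below $e'$.

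The plane $L'$ meets $B(p,2)$. Testing with $(2-|\cdot-p|)_+$ shows that $L$ does too, and that $c\gtrsim1$. Testing with $(8-|\cdot-x|)_+\operatorname{dist}(\cdot,L')$ then gives
$$
\int_{B(x,4)}\operatorname{dist}(\cdot,L')\,d\mathcal H^d_L\le Ce'.
$$
Since $L\cap B(x,4)$ contains a unit $d$-disc, the two planes are $Ce'$-close in $B(x,8)$. So $\int_{B(p,1)}\operatorname{dist}(y,L)^2d\mu\le Ce'^2$. Now (6.1) and (6.2), applied at $y$, give (6.3).

Let $G\subset E$ be a bounded Borel set on which $\int_0^1e^2\,dr/r$ is bounded, and let $r_1<1/8$. Let $G'$ consist of those $p\in G$ with $\mu(G\cap B(p,r))\ge\frac12\mu(B(p,r))$ for all $r<r_1$. Countably many such sets $G'$ cover almost all of $E$.

For $r<r_1$, average (6.3) over $x\in G\cap B(p,r)$, and sum over $p$ in a maximal $r$-separated subset of $G'\cap Y_r$. This gives
$$
\int_{G'\cap Y_r}b(y,r)^2\,d\mu(y)\le C\int_Ge(x,8r)^2\,d\mu(x).
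$$
Integrating in $dr/r$ proves (d). ∎

## 7. The remaining implications

Clearly (c) implies (d). For a radial admissible weight $\varphi(z)=g(|z|)$, the layer-cake formula gives
$$
b(x,r)\le\int_0^1|g'(t)|\,b_0(x,tr)\,dt.
$$
So (b) implies (c) for this weight, and hence implies (a).

It remains to show that (a) implies (b) and (c). We may assume that $\mu$ is finite. If $x$ is an atom, Fubini gives $\int_0^1(b+b_0)\,dr/r\le C\mu(B(x,1))/\mu(\{x\})$. This suffices, since both coefficients are bounded.

So it is enough to treat a compact set $Z$, contained in a $d$-dimensional Lipschitz graph $\Gamma$ with $d\ge1$, such that $\mu|_Z\ll\mathcal H^d_\Gamma$. We may assume $d<n$, by embedding $\mathbb R^n$ in $\mathbb R^{n+1}$ and extending $\varphi$. We must control the mass outside $Z$. Following an idea in [T], we sweep it onto $\Gamma$.

Let $J(z)$ be either $K(z)$ or $z1_{B(0,1)}(z)$, and define the subadditive operator
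$$
\mathcal S\sigma(x)=\Big(\int_0^1\Big|r^{-d}\int J\Big(\frac{z-x}r\Big)d\sigma(z)\Big|^2\frac{dr}r\Big)^{1/2}.
$$
By (T3) and Lemma 6.1, $\mathcal S\sigma<\infty$ holds $\sigma$-a.e. for every $d$-rectifiable $\sigma$.

For $y\notin Z$ put $\delta=\delta(y)=\operatorname{dist}(y,Z)$. Let $g_y$ be the multiple of $(2\delta-|\cdot-y|)_+$ with $\int g_y\,d\mathcal H^d_\Gamma=1$, so that $\operatorname{Lip}(g_y)\le C\delta^{-d-1}$. Constants may now depend on $\Gamma$. Let $\omega_y$ be the unit mass at $y$ minus $g_y\mathcal H^d_\Gamma$. For $x\in Z$ and $R=|x-y|\ge\delta$, we claim that
$$
\mathcal S\omega_y(x)\le g_y(x)\,\mathcal S\mathcal H^d_\Gamma(x)+C\delta^{1/2}R^{-d-1/2}.\tag{7.1}
$$

Suppose first that $R\ge4\delta$. Then $|\int J((z-x)/r)\,d\omega_y|$ vanishes for $r<R-2\delta$, and is at most $C$ for $|r-R|\le2\delta$. It is at most $C\delta/r$ for $r>R+2\delta$, since $\omega_y$ has total mass zero. This gives (7.1).

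Suppose next that $R<4\delta$. The scales $r>\delta$ contribute at most $C\delta^{-d}$. For $r\le\delta$ the point mass does not contribute, and replacing $g_y(z)$ by $g_y(x)$ changes the normalized integral by at most $Cr\delta^{-d-1}$. This again gives (7.1).

Now $g=\int_{Z^c}g_y\,d\mu(y)$ belongs to $L^1(\mathcal H^d_\Gamma)$. The measure $\sigma=\mu|_Z+g\mathcal H^d_\Gamma$ is $d$-rectifiable, and $\mu=\sigma+\int_{Z^c}\omega_y\,d\mu(y)$. By Minkowski's inequality, for $x\in Z$,
$$
\mathcal S\mu(x)\le\mathcal S\sigma(x)+g(x)\,\mathcal S\mathcal H^d_\Gamma(x)+C\int_{Z^c}\frac{\delta(y)^{1/2}}{|x-y|^{d+1/2}}\,d\mu(y).
$$
The last term is $\mathcal H^d$-integrable over $Z$, because $|x-y|\ge\delta(y)$. So $\mathcal S\mu<\infty$ at $\mu$-a.e. point of $Z$. The lower $d$-density of $\mu$ is positive at $\mu$-a.e. point of $Z$, so (b) and (c) follow. This completes the proof of Theorem 1.1. ∎

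## 8. Sharpness and an application

**The exponent 2 in (c) cannot be increased.** On $\mathbb R$, consider the Riesz product
$$
\mu=\prod_{j\ge1}(1+a_j\cos4^jx),\qquad a_j=\tfrac12j^{-1/2}.
$$
It is nonatomic, and it is singular because $\sum a_j^2=\infty$ [Z, Chapter V, §7]. So (a) fails.

For $r\approx4^{-k}$, write $\mu=p_k\sigma_k$, where $p_k$ is the product of the first $k$ factors. On $B(x,r)$ we have $p_k/p_k(x)=1+O(a_k)$. Summing Fourier coefficients shows that $\sigma_k-dx$ has a primitive bounded by
$$
C\sum_{j>k}a_k(3/2)^{j-k}4^{-j}\le Ca_kr.
$$
Hence $b(x,r)\le C\mathring\alpha(x,r)\le Ck^{-1/2}$ for large $k$. Thus $\int_0^1b(x,r)^p\,dr/r<\infty$ for every $x$ and every $p>2$.

**Corollary 8.1.** *Let $N$ be a norm on $\mathbb R^n$ that is smooth away from 0, and let $1\le d\le n$. Let $\mu$ be a finite measure whose lower and upper $d$-densities are positive and finite a.e. Suppose that*
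$$
I_x(t)=\int_{N(y-x)>t}\frac{y-x}{N(y-x)^{d+1}}\,d\mu(y)
$$
*has a finite limit as $t\to0$, for $\mu$-a.e. $x$. Then $\mu$ is $d$-rectifiable.*

*Proof.* Take an admissible $\varphi=g\circ N$ with $g$ smooth and $g=1$ near 0. Put $G(t)=t^{d+1}g(t)$, so that $\int_0^\infty G'=0$. By Fubini and dominated convergence,
$$
r^{-d}T_r\mu(x)=\int_0^\infty G'(t)\,I_x(tr)\,dt\to0\qquad(r\to0).
$$
So $b(x,r)\to0$ a.e., and Theorem 1.3 applies. The density bounds force $d(x)=d$, and (T2) finishes the proof. ∎
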